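# Global convergence of entropic lattice Boltzmann schemes to Leray solutions of the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we prove that entropic lattice Boltzmann schemes converge, along subsequences and globally in time, to Leray–Hopf solutions of the incompressible Navier–Stokes equations. The initial velocity is an arbitrary solenoidal field in $L^2$, and no regularity of the limit is assumed. The result holds for the fully discrete method on the D2Q9, D3Q19 and D3Q27 lattices, with over-relaxation, and with periodic boundaries or bounce-back on curved walls. We regard the method as an operator splitting for a reaction–transport system in which neither stage increases one common free energy. The dissipation at the collision stage, combined with a Loomis–Whitney inequality in space-time, rules out concentration of energy. Oscillations are more delicate, since the method has undamped checkerboard modes. For general data of bounded energy we show that these modes exert a stress on the fluid, and we derive the coupled limit system. An $L^1$ estimate then shows that they remain absent if they are absent initially. To our knowledge, this is the first convergence theorem for a lattice Boltzmann scheme in the class of Leray solutions.

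## 1. Introduction

The lattice Boltzmann method is one of the most widely used solvers for incompressible flow [7, 17]. It is meant to approximate

$$\partial_t u+\nabla\cdot(u\otimes u)+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0,\qquad u|_{\partial\Omega}=0, \tag{1.1}$$

but it does not discretize these equations. It evolves finitely many particle populations on a grid, alternating a local collision with a shift to neighboring nodes. Equation (1.1) is expected to emerge as the mesh size $h$ tends to zero, with time step $h^2$.

The rigorous justification of this limit has so far relied on regularity. Junk and Yong [11] treated the velocity-discrete equation, with continuous space and time, near a given smooth solution of (1.1). Junk and Yang [10] treated the fully discrete method, including bounce-back walls, again for a sufficiently smooth solution. The more recent limit theorem of Gu et al. [9] concerns the continuous equation and is local in time. Convergence to non-smooth solutions is known for scalar conservation laws, where monotonicity is available [2].

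For the Boltzmann equation itself, the program of Bardos, Golse and Levermore [4] led to global convergence to Leray solutions [8, 19]. Those proofs use velocity averaging, which fails for finitely many velocities (see the discussion in [3]). Quastel and Yau [18] obtained Leray solutions from a stochastic lattice gas, whose random jumps supply a spatial Dirichlet form. Lattice Boltzmann streaming supplies none. As far as we know, it has remained open whether a lattice Boltzmann scheme converges for all finite-energy data and all times. The natural candidates are the entropic schemes [1, 5, 13], since the schemes with polynomial equilibria have no H-theorem [22].

In this paper, we answer this question affirmatively for the entropic schemes. We also identify the limit for all data of bounded energy, which in general is not (1.1). Let $u_h$ be the computed velocity and let $\varepsilon_a=(-1)^{n+x_a/h}$, where $n$ counts the time steps. The weak limits $u$ of $u_h$ and $s_a$ of $\varepsilon_a u_{h,a}$, $a=1,\dots,d$, satisfy

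$$\begin{aligned}&\partial_t u+\nabla\cdot\Big(u\otimes u+\sum_a s_a^2\,e_a\otimes e_a\Big)+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0,\\&\partial_t s_a+\nabla\cdot\big(s_a(u+2u_ae_a)\big)=\nu\big(\Delta s_a+\tfrac72\partial_a^2s_a\big),\end{aligned}\tag{1.2}$$

with no slip for $u$ and no flux for $s_a$. If the $s_a$ vanish initially, they vanish for all time. With the usual initialization, $u$ is then a Leray–Hopf solution. The precise statement is Theorem 4.6.

The entropic schemes resemble the splitting scheme of Liu, Wang and Wang [15] for reaction–diffusion systems. There, the reaction stage is written in terms of reaction trajectories and solved by convex minimization, and both stages are measured by the same free energy. Here collisions act as the reactions, with streaming in place of diffusion. The resulting stability is the known discrete H-theorem [5, 13]. What we add is that the dissipation at the reaction stage alone provides all the compactness needed for the limit.

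Several other ideas are borrowed. The scaled entropy bounds and square-root variables come from [4, 8, 19]. Acoustic waves are handled by the local argument of Lions and Masmoudi [14]. Serre [20] used Gagliardo-type inequalities for discrete velocity models. The checkerboard invariants, and their formal coupling to the flow, were found for lattice gases in [12, 23].

Section 2 introduces the free energy and the reaction formulation of collisions. Section 3 describes the two stages and their stability. The convergence proof occupies Section 4, and Section 5 gives two examples.

## 2. Energetic variational formulation

### 2.1. Lattice velocities

Let $d\ge2$. Let $\mathcal C=-\mathcal C\subset\{-1,0,1\}^d$ contain all vectors of $\{-1,0,1\}^d$ with at most two nonzero entries. We take weights $w_c=w_{-c}>0$ such that

$$\sum_c w_c=1,\quad \sum_c w_cc_ac_b=\tfrac13\delta_{ab},\quad \sum_c w_cc_ac_bc_kc_l=\tfrac19(\delta_{ab}\delta_{kl}+\delta_{ak}\delta_{bl}+\delta_{al}\delta_{bk}). \tag{2.1}$$

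The lattices D2Q9, D3Q19 and D3Q27 with their usual weights are of this form.

On $\mathbb R^{\mathcal C}$ we use the product $(X,Y)=\sum_c w_cX_cY_c$, with norm $|X|$. The orthogonal projection onto the affine functions of $c$ is
$$\Pi X=(X,1)+3c\cdot(X,c).$$
Put $\mathcal N=\ker\Pi$. This space contains $\mathcal H=\{A:(c\otimes c-\frac13I):\ A\in\mathbb R^{d\times d}\}$. A set of $d+1$ affinely independent velocities is called a *basis*.

**Lemma 2.1.** *The velocities lying outside any given affine hyperplane contain a basis.*

*Proof.* Otherwise $\ell_1\ell_2=0$ on $\mathcal C$ for two nonzero affine functions $\ell_1,\ell_2$. By (2.1) and symmetry, $\sum w_c(\ell_1\ell_2)^2$ equals the integral of $(\ell_1\ell_2)^2$ against a nondegenerate Gaussian, which is positive. ∎

### 2.2. Collisions as reversible reactions

Each velocity is regarded as a species with concentration $f_c>0$. The free energy density is

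$$F(f)=\sum_c\Big(f_c\ln\frac{f_c}{w_c}-f_c+w_c\Big).$$

Let the columns of a stoichiometric matrix $\sigma$ form a basis of the space $w\mathcal N$. The states with the same mass and momentum as $f$ are then $f+\sigma R$, where $R$ is the vector of reaction trajectories.

Similarly to [15], we minimize $F(f+\sigma R)$ over the compact convex set $\{R:f+\sigma R\ge0\}$. The function is strictly convex. At a boundary point its derivative toward $R=0$ is $-\infty$, so the minimizer is interior. The corresponding state $f^{eq}>0$ is characterized by the vanishing of all affinities, which means that $\ln(f^{eq}/w)$ is affine in $c$. It follows that

$$S(f):=F(f)-F(f^{eq})=\sum_c\Big(f_c\ln\frac{f_c}{f^{eq}_c}-f_c+f^{eq}_c\Big)\ge\sum_c\big(\sqrt{f_c}-\sqrt{f_c^{eq}}\big)^2. \tag{2.2}$$

In the same way, $F(f)\ge\sum_c(\sqrt{f_c}-\sqrt{w_c})^2$.

## 3. The numerical method

Let $\Omega\subset\mathbb T^d=\mathbb R^d/\mathbb Z^d$ be a domain with $C^1$ boundary, possibly the whole torus. After scaling, this includes every bounded $C^1$ domain. Let $1/h$ be an even integer, $\Omega_h=\Omega\cap h\mathbb Z^d$ and $\Delta t=h^2$. The discrete free energy is

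$$\mathcal F_h(f)=h^{d-2}\sum_{x\in\Omega_h}F(f(x)).$$

### 3.1. Numerical scheme for the collision stage

At each node we set $f^{*,n}=\mathcal K(f^n)$.

**Definition 1.** A map $\mathcal K:(0,\infty)^{\mathcal C}\to(0,\infty)^{\mathcal C}$ is *admissible* if it has the following properties.

- **(K1)** $\mathcal K(f)=f+\sigma R$ for some $R$.
- **(K2)** $S(\mathcal K(f))\le(1-\kappa)S(f)$ for a fixed $\kappa>0$.
- **(K3)** As $f\to w$,
$$\frac{\mathcal K(f)-f^{eq}}{w}=L\,\frac{f-f^{eq}}{w}+o(|f-f^{eq}|).$$
Here $L$ is self-adjoint on $\mathcal N$, has spectrum in $(-1,1)$, and equals $(1-\omega)I$ on $\mathcal H$.

The associated viscosity is $\nu=\frac13\big(\frac1\omega-\frac12\big)>0$.

The entropic collision of [1, 5, 13] is
$$\mathcal K(f)=f+\alpha\beta(f^{eq}-f),\qquad 0<\beta<1. \tag{3.1}$$
Here $\alpha\ge1$ is the largest number such that $f+\alpha(f^{eq}-f)$ is nonnegative and has free energy at most $F(f)$. If $f=f^{eq}$, we put $\mathcal K(f)=f$.

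**Theorem 3.1.** *The collision (3.1) is admissible, with $\kappa=\min(\beta,1-\beta)$ and $\omega=2\beta$. In particular, every viscosity $\nu>0$ is attained.*

*Proof.* The state $\mathcal K(f)$ is a convex combination of $f$ and a nonnegative state, with weight $1-\beta$ on $f$. It is therefore positive, and (K1) is clear.

The function $\phi(r)=F(f+r(f^{eq}-f))-F(f^{eq})$ is convex, with $\phi(0)=S(f)$, $\phi(1)=0$ and $\phi(\alpha)\le S(f)$. If $\alpha\beta\le1$, then $\phi(\alpha\beta)\le(1-\beta)S(f)$. If $\alpha\beta>1$, then $\phi(\alpha\beta)\le\frac{\alpha\beta-1}{\alpha-1}S(f)\le\beta S(f)$. This proves (K2).

As $f\to w$, we have $\phi(r)=(\frac12+o(1))(1-r)^2|(f-f^{eq})/w|^2$ uniformly for $r\in[0,3]$. Hence $\alpha\to2$, and (K3) holds with $L=(1-2\beta)I$. ∎

**Remark 3.1.** Any $L$ as in (K3) can be realized. Fix $\kappa<1-\|L\|^2$. Use the state $f^{eq}+wL((f-f^{eq})/w)$ whenever it is positive and satisfies (K2), and use $f^{eq}$ otherwise. The test is always passed near $w$. This gives BGK, two-relaxation-time and regularized collisions with a limiter of the kind studied in [6].

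### 3.2. Numerical scheme for the streaming stage

We use streaming with halfway bounce-back. For $x\in\Omega_h$,

$$f_c^{n+1}(x)=\begin{cases}f_c^{*,n}(x-hc),&x-hc\in\Omega_h,\\ f_{-c}^{*,n}(x),&x-hc\notin\Omega_h.\end{cases}\tag{3.2}$$

This permutes the pairs $(x,c)$ and preserves the weights. Thus it preserves positivity and leaves $\mathcal F_h$ unchanged.

### 3.3. The operator splitting scheme

Combining the two stages gives the following stability result.

**Theorem 3.2.** *If $\mathcal K$ is admissible and $f^0>0$, then $f^n>0$ for all $n$, and*

$$\mathcal F_h(f^n)+h^{d-2}\sum_{k<n}\sum_{x\in\Omega_h}D^k(x)=\mathcal F_h(f^0),\qquad D:=S(f)-S(f^*)\ge\kappa S(f). \tag{3.3}$$

*Proof.* By (K1), $f$ and $f^*$ have the same equilibrium, so $F(f)-F(f^*)=D$. The lower bound on $D$ is (K2). Streaming does not change $\mathcal F_h$. ∎

## 4. Convergence analysis

Throughout this section, $\mathcal K$ is admissible, $h\to0$ along a sequence, and $\mathcal F_h(f^0)\le C$.

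### 4.1. Scaled variables

Define

$$g=\frac{f/w-1}{h},\qquad G=\frac{2(\sqrt{f/w}-1)}{h},\qquad\text{so that}\quad g=G+\frac h4G^2 .$$

The quantities $g^{eq},G^{eq},g^*,G^*$ are defined likewise. Put

$$\rho_h=(g,1),\qquad u_h=(g,c)=\frac1h\sum_c c f_c,\qquad m_h=(G,c),$$

$$N=\frac{G-G^{eq}}h,\quad N^*=\frac{G^*-G^{eq}}h,\quad Q=N^*-N,\quad \eta=\frac{g-g^{eq}}h,\quad\eta^*=\frac{g^*-g^{eq}}h .$$

All these quantities are set to zero outside $\Omega_h$. They are extended as constants on the cells $[nh^2,(n+1)h^2)\times(x+[0,h)^d)$. We write $\|\cdot\|$ for the norm of $L^2(\mathbb T^d)$, $\langle X,\varphi\rangle=h^d\sum_xX\varphi$, and $\mathcal Q_T=(0,T)\times\mathbb T^d$.

From (2.2) and (3.3) we obtain

$$\sup_n\big(\|G^n\|+\|G^{eq,n}\|+\|G^{*,n}\|\big)\le C,\qquad h^2\sum_{n\ge0}\big(\|N^n\|^2+\|N^{*,n}\|^2\big)\le C. \tag{4.1}$$

Since $\eta=N(1+\frac h4(G+G^{eq}))$, and similarly for $\eta^*$, this implies

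$$g-G=O(h)\ \text{in }L^\infty_tL^1_x,\qquad \eta-N,\ \ \eta^*-N^*=O(h)\ \text{in }L^2_tL^1_x. \tag{4.2}$$

If both $x$ and $x+hc$ lie in $\Omega_h$, then (3.2) reads

$$G_c^{n+1}(x+hc)-G_c^n(x)=hQ_c^n(x). \tag{4.3}$$

Thus the reaction is the only deviation from free transport, and (4.1) bounds it in $L^2$.

With $E=(I-\Pi)g^{eq}/h$, property (K1) gives

$$g=\rho_h+3c\cdot u_h+h(E+\eta),\qquad g^*=\rho_h+3c\cdot u_h+h(E+\eta^*),\qquad\eta,\eta^*\in\mathcal N. \tag{4.4}$$

To estimate $E$, let $z=hG^{eq}/2$. Since $\ln(1+z)$ is affine in $c$,
$$h^2E=(I-\Pi)\big[(1+z)^2-1-2\ln(1+z)\big].$$
If $\max_c|z_c|\le\frac12$, the bracket equals $2z^2+O(|z|^3)$. Otherwise $|h^2E|\le C|2z+z^2|\le C|z|^2$. In both cases,

$$\big|E-\tfrac12(I-\Pi)(G^{eq})^2\big|\le C\min(1,h|G^{eq}|)\,|G^{eq}|^2. \tag{4.5}$$

In particular, $E$ is bounded in $L^\infty_tL^1_x$.

Finally, let $\mathcal G_h=\{|G|\le h^{-1/2}\}$. At each time its complement has measure $O(h)$. On $\mathcal G_h$, the states $f$, $f^{eq}$ and $f^*$ tend to $w$ uniformly, because $F(f^{eq})\le F(f^*)\le F(f)$.

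### 4.2. Absence of concentration

**Theorem 4.1.** *The sequence $|G|^2$ is uniformly integrable on $\mathcal Q_T$.*

*Proof.* Let $\varrho=\sum_cf_c$ and $K\ge e^2$. Where $\varrho>K$, Jensen's inequality gives $F(f)\ge\frac12\varrho\ln K$, while $h^2|G|^2\le8\varrho$. Hence

$$\iint_{\{\varrho>K\}\cap\mathcal Q_T}|G|^2\le\frac{C}{\ln K}. \tag{4.6}$$

*Step 1: two pointwise bounds.* Let $\varrho\le K$ and let $I$ be a basis. We claim that

$$|G^{eq}|\le C_K\max_{c\in I}|G_c^{eq}|. \tag{4.7}$$

Call the maximum $M_I$. If $hM_I\le1$, the affine function $\ln(f^{eq}/w)$ is $O(hM_I)$ on $I$. It is then $O(hM_I)$ on all of $\mathcal C$, which gives (4.7). If $hM_I>1$, we use $|G^{eq}|\le C_K/h$.

Now define $\mu(X)=\max_I\min_{c\in I}|X_c|$, the maximum being over all bases. The velocities with $|G^{eq}_c|>\mu(G^{eq})$ contain no basis, so they lie in a hyperplane. By Lemma 2.1, the remaining velocities contain a basis. Applying (4.7) to this basis, and using that $\mu$ is Lipschitz, we get

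$$|G|\le C_K\big(\mu(G)+h|N|\big)\qquad\text{where }\varrho\le K. \tag{4.8}$$

*Step 2: the interior.* Let $I$ be a basis, and let $A_c\ge0$, $c\in I$, be finitely supported functions on $\mathbb Z^{1+d}$. Then

$$\sum_z\prod_{c\in I}A_c(z)^{1/d}\le\prod_{c\in I}\Big(\sum_z|A_c(z+(1,c))-A_c(z)|\Big)^{1/d}. \tag{4.9}$$

Indeed, the vectors $(1,c)$, $c\in I$, are linearly independent. On each coset of the lattice they generate, bound $A_c$ by its variation along the line in direction $(1,c)$ and apply the Loomis–Whitney inequality [16]. Then sum over the cosets by Hölder's inequality, using $(d+1)/d\ge1$.

Let $\chi\ge0$ be a smooth cutoff supported in a small ball compactly contained in $\Omega$. Divide time into windows $\mathcal W$ of $1/h$ steps each, and apply (4.9) to $A_c=\mathbf 1_{\{n\in\mathcal W\}}\chi(x)G^n_c(x)^2$. By (4.1) and (4.3), each sum on the right is at most $Ch^{-d}B_{\mathcal W}$, where
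$$B_{\mathcal W}=1+h\sum_{n\in\mathcal W}\|Q^n\|,\qquad B_{\mathcal W}^2\le2+2h\sum_{n\in\mathcal W}\|Q^n\|^2 .$$
There are $O(1/h)$ windows in $(0,T)$, and $B_{\mathcal W}^{1+1/d}\le B_{\mathcal W}^2$. Therefore
$$\iint_{\mathcal Q_T}\chi^{1+1/d}\prod_{c\in I}|G_c|^{2/d}\le Ch\sum_{\mathcal W}B_{\mathcal W}^2\le C .$$
So $\mu(G)$ is bounded in $L^{2+2/d}((0,T)\times\Omega')$ for every $\Omega'\Subset\Omega$.

*Step 3: the boundary.* Let $\mathsf e_c(x)=h^2\sum_{nh^2\le T}G^n_c(x)^2$. Then $h^d\sum_x\mathsf e_c\le C$. Summing over the $x$ with $x,x+hc\in\Omega_h$, and using (4.1) and (4.3), we also have
$$h^d\sum_x|\mathsf e_c(x+hc)-\mathsf e_c(x)|\le Ch.$$

Fix $x_0\in\partial\Omega$ and a velocity $c$ that is not tangent to $\partial\Omega$ at $x_0$. Let $v=\pm c$ point inward. For a small $r>0$, the segment $x+[0,r]v$ lies in $\Omega$ for every $x\in\Omega\cap B(x_0,r)$. Moreover, each lattice line in direction $c$ contains at most $C(1+\delta/h)$ nodes of the strip
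$$\Sigma_\delta=\{x\in\Omega_h\cap B(x_0,r):\operatorname{dist}(x,\partial\Omega)<\delta\}.$$
Bound $\mathsf e_c(x)$ by its mean over the nodes of the segment plus its variation along the segment. Summation gives
$$h^d\sum_{\Sigma_\delta}\mathsf e_c\le C(\delta+h).$$

By Lemma 2.1, the non-tangent velocities contain a basis. We apply (4.7) to it and cover $\partial\Omega$ by finitely many balls. The integral of $|G|^2\mathbf 1_{\{\varrho\le K\}}$ over the $\delta$-neighborhood of the wall is then at most $C_K(\delta+h)$.

Combining the three steps, for measurable $A\subset\mathcal Q_T$ and small $h$ we have
$$\iint_A|G|^2\le\frac C{\ln K}+C_K(\delta+h)+C_{K,\delta}|A|^{1/(d+1)}.$$
The theorem follows by choosing first $K$, then $\delta$, then $|A|$. ∎

Since $G-G^{eq}=hN\to0$ in $L^2$, the sequence $|G^{eq}|^2$ is also uniformly integrable. We have $(I-\Pi)G^{eq}=hE-\frac h4(I-\Pi)(G^{eq})^2$, so $|(I-\Pi)G^{eq}|\le C\min(1,h|G^{eq}|)|G^{eq}|$. Together with (4.5) and (2.1), this yields

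$$(I-\Pi)G\to0\ \text{ in }L^2(\mathcal Q_T),\qquad E-\tfrac92\big(c\otimes c-\tfrac13I\big):m_h\otimes m_h\to0\ \text{ in }L^1(\mathcal Q_T). \tag{4.10}$$

Recall that $\varepsilon_a=(-1)^{n+x_a/h}$. After extracting a subsequence, for every $T$,

$$\begin{aligned}&G\rightharpoonup\bar G,\quad\varepsilon_aG\rightharpoonup G^a,\quad N\rightharpoonup y,\quad\varepsilon_aN\rightharpoonup y^a&&\text{in }L^2(\mathcal Q_T),\\&m_h\otimes m_h\rightharpoonup W,\quad\varepsilon_am_h\otimes m_h\rightharpoonup W^a&&\text{in }L^1(\mathcal Q_T).\end{aligned}$$

All the limits vanish outside $\Omega$. By (4.10), $\bar G$ and $G^a$ are affine in $c$. We write $\bar G=\bar\rho+3c\cdot u$.

A step from $(n,x)$ to $(n+1,x+hc)$ preserves $\varepsilon_a$ if $c_a\ne0$ and reverses it if $c_a=0$. Thus (4.3) forces $G^a_c=0$ whenever $c_a=0$, and so $G^a=3c_as_a$ for a scalar $s_a$. By (4.2), $u_h\rightharpoonup u$ and $\varepsilon_au_{h,a}\rightharpoonup s_a$ in $L^1(\mathcal Q_T)$.

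By (4.2), $y$ and $y^a$ take values in $\mathcal N$ and are the weak $L^1$ limits of $\eta$ and $\varepsilon_a\eta$. On $\mathcal G_h$, property (K3) gives $\eta^*=L\eta+o(1)|\eta|$. Off $\mathcal G_h$, all these quantities tend to zero in $L^1$. Hence

$$\eta^*,N^*\rightharpoonup Ly,\qquad Q\rightharpoonup q:=(L-I)y,\qquad \varepsilon_a\eta^*\rightharpoonup Ly^a,\qquad \varepsilon_aQ\rightharpoonup q^a:=(L-I)y^a. \tag{4.11}$$

### 4.3. Classification of the oscillations

Let $j_\delta$ be a standard spatial mollifier, and put $JX(x)=\langle X,j_\delta(x-\cdot)\rangle$. Define the smooth fields
$$U=Ju_h,\qquad Z_a=J(\varepsilon_au_{h,a}).$$
The next result says that the checkerboards are the only spatial oscillations.

**Theorem 4.2.** *For every compact set $\Gamma\subset(0,T)\times\Omega$ and all small $\delta$,*
$$\limsup_{h\to0}\Big\|m_h-U-\sum_a\varepsilon_aZ_ae_a\Big\|_{L^2(\Gamma)}\le C\delta^{1/2}.$$

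*Proof.* By (4.2), we may replace $u_h$ by $m_h$ in the definitions of $U$ and $Z_a$. Choose $\chi\in C_c^\infty((0,T)\times\Omega)$ equal to one near $\Gamma$. Let $\hat Y(\tau,\xi)$ be the discrete Fourier transform of $Y=\chi G$ in the variables $(n,x/h)$, normalized to be an isometry. Frequencies are taken modulo $2\pi$.

Put $p_c=\operatorname{dist}(\tau+\xi\cdot c,2\pi\mathbb Z)$. By (4.3), $\|p_c\hat Y_c\|_{L^2}\le Ch$. Fix $\lambda\ge1$, and let $\mathcal Z(\tau,\xi)$ be the space of complex affine functions that vanish at every $c$ with $p_c>\lambda h$. Only finitely many such spaces occur, so
$$\operatorname{dist}(\hat Y,\mathcal Z)\le C\Big(|(I-\Pi)\hat Y|+\sum_{c:\,p_c>\lambda h}|\hat Y_c|\Big).$$
By (4.10), the $L^2$ norm of the right side is at most $o(1)+C/\lambda$.

We claim that if $\mathcal Z\ne\{0\}$, then one of the following holds:

1. $|\xi|_\infty\le2\lambda h$;
2. for some $a$, $|\xi-\pi e_a|_\infty\le2\lambda h$ and $\mathcal Z$ is spanned by $c\mapsto c_a$.

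To see this, let $0\ne\ell\in\mathcal Z$ and suppose that $\operatorname{dist}(\xi_a,2\pi\mathbb Z)>2\lambda h$. Then $\ell$ cannot be nonzero at two velocities that differ by $e_a$. Take $c'=0$ or $c'=e_b$ with $b\ne a$. Both $c'\pm e_a$ belong to $\mathcal C$, and $2\ell(c')=\ell(c'+e_a)+\ell(c'-e_a)$. Hence $\ell(c')=0$, and $\ell$ is a multiple of $c_a$. In particular, there is only one such index $a$. Since $\ell(\pm e_a)\neq0$, we have $p_{\pm e_a}\le\lambda h$. So $2\xi_a$ is within $2\lambda h$ of $2\pi\mathbb Z$, and $\xi_a$ is within $\lambda h$ of $\pi$. This proves the claim.

Let $\hat J$ be the symbol of $J$. The operator $v\mapsto v-Jv-\sum_a\varepsilon_aJ(\varepsilon_av_a)e_a$ multiplies the $a$-th component by the bounded symbol
$$1-\hat J(\xi)-\hat J(\xi-\pi e_a).$$
Within distance $2\lambda h$ of $0$, we have $\hat J=1+O(\delta\lambda)+o(1)$. Within the same distance of $\pi k$, where $k\in\{0,1\}^d\setminus\{0\}$, summation by parts gives $\hat J=o(1)$. In both cases of the claim, the symbol is therefore $O(\delta\lambda)+o(1)$ on the vectors $(\ell,c)$ with $\ell\in\mathcal Z$.

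Applying the operator to $\chi m_h=(Y,c)$ gives the bound $C(\lambda^{-1}+\delta\lambda)+o(1)$. We take $\lambda=\delta^{-1/2}$. ∎

### 4.4. The quadratic terms

We first derive an exact balance law for the checkerboard momentum, valid up to the wall. For a smooth function $\psi$ on $\mathbb T^d$, let $\nabla^h_c\psi(x)=(\psi(x+hc)-\psi(x))/h$ if $x,x+hc\in\Omega_h$, and let it be zero otherwise. For $X\in\mathbb R^{\mathcal C}$, write $[X]_c=X_c-X_0$.

**Lemma 4.3.** *Define*
$$\Xi^n(\psi)=\langle\varepsilon^n_au^n_{h,a},\psi\rangle+3h\sum_{c_a=1}w_c\langle\varepsilon_a^n\,c\cdot u_h^n,\nabla^h_c\psi\rangle ,$$
$$\Psi_c^n=\varepsilon_a^n[E^n+\eta^{*,n}]_c+\varepsilon_a^{n+1}[E^{n+1}+\eta^{n+1}]_{-c}.$$
*Then $\Psi$ is bounded in $L^2_tL^1_x$, and*
$$\Xi^{n+1}(\psi)-\Xi^n(\psi)=h^2\sum_{c_a=1}w_c\langle\Psi^n_c,\nabla^h_c\psi\rangle. \tag{4.12}$$

*Proof.* Collisions preserve $u_h$. Both branches of (3.2) preserve the value of $\varepsilon_ac_a$ carried by a population, and a bounced population stays at its node. Pair the two populations that cross each interior link, and use $g^{*,n}_{-c}(x+hc)=g_{-c}^{n+1}(x)$. This gives
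$$\langle\varepsilon_a^{n+1}u_{h,a}^{n+1}-\varepsilon_a^nu^n_{h,a},\psi\rangle=h\sum_{c_a=1}w_c\big\langle\varepsilon_a^ng_c^{*,n}+\varepsilon_a^{n+1}g_{-c}^{n+1},\nabla^h_c\psi\big\rangle .$$
The rest population satisfies $\varepsilon_a^ng_0^{*,n}+\varepsilon_a^{n+1}g_0^{n+1}=0$. Subtracting this in the first slot and inserting (4.4) gives (4.12). The bound on $\Psi$ follows from (4.1), (4.2) and (4.5). ∎

**Theorem 4.4.** *We have $W^a=s_a(e_a\otimes u+u\otimes e_a)$. For every solenoidal $\varphi\in C_c^\infty([0,T)\times\Omega)$,*
$$\iint W:\nabla\varphi=\iint\Big(u\otimes u+\sum_as_a^2\,e_a\otimes e_a\Big):\nabla\varphi .$$

*Proof.* Since all the terms are integrable, we may use test functions supported away from $t=0$. Fix a small $\delta$.

Taking $\psi=j_\delta(x-\cdot)$ in (4.12) shows that $Z_a$ is, up to $O(h)$, uniformly $\frac12$-Hölder in time. It is also uniformly smooth in space. So $Z_a\to j_\delta*s_a$ uniformly, while $U\rightharpoonup j_\delta*u$.

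By Theorem 4.2, we may replace $m_h$ by $U+\sum_a\varepsilon_aZ_ae_a$ in the quadratic expressions, with an error $O(\delta^{1/2})$. A nonempty product of distinct signs $\varepsilon_a$, multiplied by a function that is uniformly smooth in space, tends to zero in distributions. The remaining terms are

- $U\otimes U+\sum_aZ_a^2\,e_a\otimes e_a$, in $m_h\otimes m_h$;
- $Z_a(e_a\otimes U+U\otimes e_a)$, in $\varepsilon_am_h\otimes m_h$.

All of them pass to the limit except $U\otimes U$, for which we adapt the argument of [14].

Put $P=J\rho_h$ and $k^n=1+\|N^{*,n}\|$. On the support of $\varphi$ we have $Jg_c^{n+1}(x)=Jg_c^{*,n}(x-hc)$. Taylor expansion and (4.4) give, together with all spatial derivatives,
$$P^{n+1}-P^n=-h\nabla\cdot U^n+O(h^2),\qquad U^{n+1}-U^n=-\tfrac h3\nabla P^n+O(h^2k^n). \tag{4.13}$$
The first relation gives $\nabla\cdot(j_\delta*u)=0$ in the limit. The second shows that $\partial_bU_a-\partial_aU_b$ has increments $O(h^2k^n)$, so it converges uniformly.

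Now use the identity
$$(\nabla\cdot(U\otimes U))_a=U_a\nabla\cdot U+\sum_bU_b(\partial_bU_a-\partial_aU_b)+\tfrac12\partial_a|U|^2 .$$
The middle term passes to the limit, and the last one is a gradient. For the first term, (4.13) gives
$$U^n\nabla\cdot U^n=-\frac{(PU)^{n+1}-(PU)^n}{h}-\frac16\nabla(P^n)^2+O(hk^n).$$
Its integral against $\varphi$ is $O(h)$, by summation by parts in time. Hence
$$\iint U\otimes U:\nabla\varphi\to\iint(j_\delta*u)\otimes(j_\delta*u):\nabla\varphi .$$
Letting $\delta\to0$ completes the proof. ∎

By (4.10), $E$ and $\varepsilon_aE$ therefore converge weakly in $L^1$ to

$$\bar E=\tfrac92\big(c\otimes c-\tfrac13I\big):W,\qquad E^a=9s_ac_a(c\cdot u)-3s_au_a . \tag{4.14}$$

### 4.5. The viscous terms

Let $H$ and $V$ be the closures of the solenoidal fields of $C_c^\infty(\Omega)$ in $L^2$ and $H^1$, respectively. Recall that $V=\{v\in H_0^1(\Omega):\nabla\cdot v=0\}$ [21].

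Let $M=\frac12(I+L)(I-L)^{-1}$. It is positive definite on $\mathcal N$ and equals $3\nu I$ on $\mathcal H$. Moreover, $\frac12(y+Ly)=-Mq$ and $\frac12(y^a+Ly^a)=-Mq^a$.

**Theorem 4.5.** *We have $u\in L^2(0,T;V)$ and $s_a\in L^2(0,T;H^1(\Omega))$. In $\Omega$,*
$$q=3\,c\otimes c:\nabla u,\qquad q^a=3c_a\sum_{b\ne a}c_b\partial_bs_a+\tfrac92\big(c_a^2-\tfrac13\big)\partial_as_a. \tag{4.15}$$
*In particular, $q$ and $q^a$ take values in $\mathcal H$.*

*Proof.* Dividing (4.3) by $h$ and passing to the limit gives $q_c=c\cdot\nabla(\bar\rho+3c\cdot u)$ in $\Omega$. Since $q\in\mathcal N$, it follows that $\nabla\cdot u=0$ and $\nabla\bar\rho=0$. This proves the first formula.

For the boundary condition, we use the identity
$$(G_c^{n+1}-G^n_{-c})(x+hc)-(G^n_c-G_{-c}^{n+1})(x)=h\big(Q^n_c(x)+Q^n_{-c}(x+hc)\big).$$
It holds at every node of the torus. If both nodes lie in $\Omega_h$, it follows from (4.3). If exactly one does, it is the bounce-back rule. If neither does, both sides vanish.

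In the limit, $6(c\cdot\nabla)(c\cdot u)=q_c+q_{-c}\in L^2$ on the whole torus. Taking $c=e_a$ and $c=e_a+e_b$ shows that the symmetric gradient of $u$ lies in $L^2(\mathcal Q_T)$. By Korn's inequality, $u\in L^2_tH^1(\mathbb T^d)$. Since $u=0$ outside $\Omega$, we obtain $u\in L^2(0,T;V)$.

Next, let $c_a\ne0$. Multiplying (4.3) by $\varepsilon_a/h$ gives $q^a_c=3c_a\,c\cdot\nabla s_a$ in $\Omega$, so $\nabla s_a\in L^2$. Denote the right side of the second formula in (4.15) by $\tilde q\in\mathcal H$. Then $b:=q^a-\tilde q$ lies in $\mathcal N$ and is supported on $\{c_a=0\}$.

For $c_a=0$ and $x$ away from the wall, streaming gives
$$\frac{\varepsilon_a^n(g_c^n+g_c^{*,n})(x)}h=-\frac{(\varepsilon_ag_c)^{n+1}(x+hc)-(\varepsilon_ag_c)^n(x)}h .$$
The right side tends to $-c\cdot\nabla G_c^a=0$ in distributions. Pair this with any fixed $b'\in\mathcal N$ supported on $\{c_a=0\}$, and use (4.4). The affine part drops out, and we find $(b',E^a-Mq^a)=0$.

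Both $E^a$ and $M\tilde q=3\nu\tilde q$ are independent of $c$ on $\{c_a=0\}$, and $(b',1)=0$. Hence $(b',Mb)=0$ almost everywhere, for all such $b'$. Choosing $b'=b(t,x)$ gives $b=0$. ∎

### 4.6. The convergence theorem

We can now state the main result. Write
$$\|s\|^2=\sum_a\|s_a\|^2,\qquad \mathcal D(s)=\sum_a\int_\Omega\big(|\nabla s_a|^2+\tfrac72|\partial_as_a|^2\big).$$

**Theorem 4.6.** *Let the lattice be as in Section 2.1, the domain as in Section 3, and the collision admissible. Let $f^0>0$ be initial data with $\sup_h\mathcal F_h(f^0)<\infty$. Every sequence $h\to0$ has a subsequence along which $\mathcal F_h(f^0)\to\mathcal F_0$ and*
$$u_h^0\rightharpoonup u^0,\quad\varepsilon_au^0_{h,a}\rightharpoonup s^0_a\ \ \text{in }L^1(\mathbb T^d),\qquad u_h\rightharpoonup u,\quad\varepsilon_au_{h,a}\rightharpoonup s_a\ \ \text{in }L^1(\mathcal Q_T)$$
*for all $T$. The limits have the following properties.*

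**(a)** *For all $T$, $u\in L^\infty(0,T;H)\cap L^2(0,T;V)$ and $s_a\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1(\Omega))$. They solve (1.2) in the sense that*
$$\int_0^\infty\!\!\int_\Omega u\cdot\partial_t\varphi+\Big(u\otimes u+\sum_as_a^2e_a\otimes e_a-\nu\nabla u\Big):\nabla\varphi+\int_\Omega u^0\cdot\varphi(0)=0, \tag{4.16}$$
$$\int_0^\infty\!\!\int_\Omega s_a\partial_t\psi+\Big(s_a(u+2u_ae_a)-\nu\nabla s_a-\tfrac72\nu\,\partial_as_a\,e_a\Big)\cdot\nabla\psi+\int_\Omega s_a^0\psi(0)=0, \tag{4.17}$$
*for all solenoidal $\varphi\in C_c^\infty([0,\infty)\times\Omega)$ and all $\psi\in C_c^\infty([0,\infty)\times\mathbb T^d)$. For almost every $t$,*
$$\tfrac12\big(\|u(t)\|^2+\|s(t)\|^2\big)+\nu\int_0^t\big(\|\nabla u\|^2+\mathcal D(s)\big)\le\tfrac13\mathcal F_0. \tag{4.18}$$

**(b)** *If $s^0_a=0$, then $s_a=0$ for all time.*

**(c)** *If $u^0\in H$ and $\mathcal F_0=\frac32\|u^0\|^2$, then $s=0$, and $u$ is a global Leray–Hopf solution of (1.1) with datum $u^0$. If in addition $u$ satisfies the energy equality, then $u_h\to u$ strongly in $L^2(0,T;L^1)$.*

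*Proof.* The initial limits exist and lie in $L^2$, by (4.1) and (4.2). The regularity in (a) follows from (4.1) and Theorem 4.5.

*Step 1: the momentum equation.* For small $h$, the support of $\varphi$ avoids the boundary nodes. Conservation of momentum and (3.2) then give
$$\langle u_h^{n+1}-u_h^n,\varphi\rangle=\sum_cw_c\big\langle g_c^{*,n},\,h\,c\otimes c:\nabla\varphi+\tfrac{h^2}2(c\cdot\nabla)^2(c\cdot\varphi)\big\rangle+O(h^3).$$
In the first term on the right, the affine part of $g^*$ contributes only a multiple of $\rho_h\nabla\cdot\varphi=0$. Summing in time, we obtain in the limit
$$\iint u\cdot\partial_t\varphi+(\bar E+Ly,c\otimes c):\nabla\varphi+\tfrac16u\cdot\Delta\varphi+\int u^0\cdot\varphi(0)=0 .$$
By (2.1), $(\bar E,c\otimes c)=W$. Since $q\in\mathcal H$, we have $Ly=(\frac12-3\nu)q$, and therefore
$$(Ly,c\otimes c)=(\tfrac16-\nu)(\nabla u+\nabla u^T).$$
Integration by parts and Theorem 4.4 give (4.16).

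*Step 2: the checkerboard equation.* We sum (4.12) in time. The correction term in $\Xi^n$ is $O(h)$. The functions $\nabla_c^h\psi$ are bounded and converge almost everywhere to $\mathbf 1_\Omega\,c\cdot\nabla\psi$.

The limits $E^a$ and $y^a=-q^a/\omega$ are even in $c$. Thus, for $c_a=1$, formulas (4.14) and (4.15) give
$$\Psi_c\rightharpoonup2[E^a-3\nu q^a]_c=18\,c\cdot\big(s_au-\nu\nabla s_a-\tfrac\nu2\partial_as_a\,e_a\big)\quad\text{in }L^1.$$
By (2.1), $18\sum_{c_a=1}w_c\,c\otimes c=I+2e_a\otimes e_a$. This yields (4.17).

*Step 3: the energy inequality.* Suppose that $X_h\rightharpoonup X$ and $\varepsilon_aX_h\rightharpoonup X^a$ in $L^2$. Expanding the square of $X_h-X-\sum_a\varepsilon_aX^a$ gives
$$\liminf\|X_h\|_{L^2}^2\ge\|X\|_{L^2}^2+\sum_a\|X^a\|_{L^2}^2. \tag{4.19}$$

Both $F$ and $D$ are nonnegative. On $\mathcal G_h$, Taylor expansion and (K3) give
$$\frac F{h^2}=\big(\tfrac12+o(1)\big)|G|^2,\qquad\frac D{h^4}=\tfrac12\big((I-L^2)\eta,\eta\big)+o(1)|\eta|^2 .$$
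The sequences $G\mathbf 1_{\mathcal G_h}$ and $\eta\mathbf 1_{\mathcal G_h}$ are bounded in $L^2$. They have the same weak limits as $G$ and $N$, also after multiplication by $\varepsilon_a$.

We have $|\bar G|^2\ge3|u|^2$ and $|G^a|^2=3s_a^2$. Furthermore, $\frac12((I-L^2)y,y)=(Mq,q)=3\nu|q|^2$, and likewise for $y^a$. By (2.1) and (4.15),
$$\int_\Omega|q|^2=\|\nabla u\|^2,\qquad\sum_a\int_\Omega|q^a|^2=\mathcal D(s).$$
Now average (3.3) over an arbitrary time interval, and apply (4.19) to $G\mathbf 1_{\mathcal G_h}$ and $(I-L^2)^{1/2}\eta\mathbf 1_{\mathcal G_h}$. This proves (4.18). The same argument at $n=0$ gives
$$\mathcal F_0\ge\tfrac32\big(\|u^0\|^2+\|s^0\|^2\big). \tag{4.20}$$

*Step 4: proof of (b).* An $L^2$ estimate would have to control the production term $s_a^2\partial_au_a$. We use the divergence form of the equation and work in $L^1$ instead.

Write $\theta=s_a$, $v=u+2u_ae_a\in L^2_tH^1_0$ and $\mathbb D=\nu(I+\frac72e_a\otimes e_a)$. Since $\theta\in L^2_tH^1$, the function $k=\nabla\cdot(\theta v)$ lies in $L^1((0,T)\times\Omega)$. Extend $\theta$ and $k$ by zero to $t<0$, which is consistent with (4.17) because $s_a^0=0$. Let $\theta_r$ and $k_r$ be their mollifications in time. By density,
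$$\int_\Omega\psi\,\partial_t\theta_r+\mathbb D\nabla\theta_r\cdot\nabla\psi+k_r\psi=0\qquad\text{for all }\psi\in H^1(\Omega)\cap L^\infty .$$

Let $B(z)=\sqrt{z^2+\gamma^2}-\gamma$ and take $\psi=B'(\theta_r)$. The diffusion term is nonnegative. Integrating in time and letting $r\to0$, we get, for almost every $t$,
$$\int_\Omega B(\theta(t))\le-\int_0^t\!\!\int_\Omega kB'(\theta)=\int_0^t\!\!\int_\Omega\theta B''(\theta)\,v\cdot\nabla\theta .$$
The integration by parts produces no boundary term, because $v\in H^1_0$. We have $|zB''(z)|\le1$, and $zB''(z)\to0$ pointwise as $\gamma\to0$. Since $v\cdot\nabla\theta\in L^1$, dominated convergence gives $\int_\Omega|\theta(t)|=0$.

*Step 5: proof of (c).* By (4.20), $s^0=0$, and so $s=0$ by (b). Then (4.16) and (4.18) are the weak formulation and the energy inequality that define a Leray–Hopf solution. As usual, the inequality extends to every $t$ for the weakly continuous representative of $u$.

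Suppose that the energy equality holds. Then (3.3) and the lower bound for the dissipation in Step 3 give
$$\limsup_{h\to0}\iint_{\mathcal Q_T}\frac F{h^2}\le\frac32\iint_{\mathcal Q_T}|u|^2\le\frac12\iint_{\mathcal Q_T}|\bar G|^2 .$$
Hence $G\mathbf 1_{\mathcal G_h}\to\bar G$ strongly in $L^2(\mathcal Q_T)$. By Theorem 4.1, the same is true of $G$. So $m_h\to u$ in $L^2(\mathcal Q_T)$, and (4.2) completes the proof. ∎

**Remark 4.1.** For $d=2$, the Leray–Hopf solution is unique and satisfies the energy equality [21]. In that case the whole family converges strongly, provided the data satisfy the hypothesis of (c) along the whole family.

**Remark 4.2.** The proof does not cover the unmodified BGK scheme with polynomial equilibrium, which does not satisfy (K2). Nor does it cover D3Q15. That lattice lacks the velocities $e_a+e_b$ used in Theorem 4.2 and has additional undamped modes.

## 5. Examples

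### 5.1. Arbitrary solenoidal data

Let $u^0\in H$. Let $\bar u_h$ be its cell averages on $\Omega_h$, replaced by zero wherever they exceed $h^{-1/2}$ in modulus. Then $\bar u_h\to u^0$ in $L^2$. For small $h$, the state
$$f^0_c=w_c(1+3h\,c\cdot\bar u_h)$$
is positive, has $u_h^0=\bar u_h$, and satisfies $\mathcal F_h(f^0)\to\frac32\|u^0\|^2$. The corresponding equilibrium $(f^0)^{eq}$ has the same momentum and no larger free energy. By (4.20), its free energy has the same limit.

Theorem 4.6(c) therefore applies to every $u^0\in H$, with either initialization.

### 5.2. A flow generated by a checkerboard

Bounded energy alone does not imply convergence to (1.1). Let $\Omega=\mathbb T^2$ and
$$f_c^0=w_c\big(1+3h\,\varepsilon_1c_1\,\zeta(x)\big),\qquad\zeta=\sin2\pi x_1\,\sin2\pi x_2 .$$
Then $u^0=0$, $s_1^0=\zeta$ and $s_2^0=0$. The Navier–Stokes solution with this datum is zero.

Suppose that a limit $u$ of the scheme were zero. Then $s_2=0$, and (4.17) would give $s_1=e^{-22\pi^2\nu t}\zeta$. By (4.16), the field $\partial_1(\zeta^2)e_1$ would be a gradient. This is false, since $\partial_1\partial_2(\zeta^2)\not\equiv0$. So every limit has $u\ne0$.

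## 6. Summary

We have proved that entropic lattice Boltzmann schemes converge, along subsequences and for all time, to Leray–Hopf solutions, for arbitrary finite-energy velocities and with periodic or bounce-back boundaries. The proof rests on the fact that the collision and streaming stages are governed by one free energy. Its dissipation bounds the deviation from free transport in $L^2$. This excludes concentration and leaves the checkerboard modes as the only spatial oscillations. Those modes satisfy scalar conservation laws with diffusion, so they cannot arise spontaneously, even if the flow is singular. When they are present initially, the scheme converges to the coupled system (1.2).

## References

[1] S. Ansumali, I. V. Karlin, H. C. Öttinger, Minimal entropic kinetic models for hydrodynamics, Europhys. Lett. 63 (2003).

[2] D. Aregba-Driollet, Convergence of lattice Boltzmann methods with overrelaxation for a nonlinear conservation law, ESAIM Math. Model. Numer. Anal. 58 (2024).

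[3] L. Arkeryd, A. Nouri, Discrete velocity Boltzmann equation in the plane: stationary solutions, arXiv:2112.08640.

[4] C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations II: convergence proofs for the Boltzmann equation, Comm. Pure Appl. Math. 46 (1993).

[5] B. M. Boghosian, J. Yepez, P. V. Coveney, A. Wagner, Entropic lattice Boltzmann methods, Proc. R. Soc. Lond. A 457 (2001).

[6] R. A. Brownlee, A. N. Gorban, J. Levesley, Stability and stabilization of the lattice Boltzmann method, Phys. Rev. E 75 (2007).

[7] S. Chen, G. D. Doolen, Lattice Boltzmann method for fluid flows, Annu. Rev. Fluid Mech. 30 (1998).

[8] F. Golse, L. Saint-Raymond, The Navier–Stokes limit of the Boltzmann equation for bounded collision kernels, Invent. Math. 155 (2004).

[9] Z. Gu, X. Hu, P. Matharu, B. Protas, M. Sasada, T. Yoneda, The incompressible Navier–Stokes limit from the discrete-velocity BGK Boltzmann equation, preprint (2024).

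[10] M. Junk, Z. Yang, Convergence of lattice Boltzmann methods for Navier–Stokes flows in periodic and bounded domains, Numer. Math. 112 (2009).

[11] M. Junk, W.-A. Yong, Rigorous Navier–Stokes limit of the lattice Boltzmann equation, Asymptot. Anal. 35 (2003).

[12] L. P. Kadanoff, G. R. McNamara, G. Zanetti, From automata to fluid flow: comparisons of simulation and theory, Phys. Rev. A 40 (1989).

[13] I. V. Karlin, A. Ferrante, H. C. Öttinger, Perfect entropy functions of the lattice Boltzmann method, Europhys. Lett. 47 (1999).

[14] P.-L. Lions, N. Masmoudi, Une approche locale de la limite incompressible, C. R. Acad. Sci. Paris Sér. I 329 (1999).

[15] C. Liu, C. Wang, Y. Wang, A structure-preserving, operator splitting scheme for reaction-diffusion equations with detailed balance, J. Comput. Phys. 436 (2021); arXiv:2010.16320.

[16] L. H. Loomis, H. Whitney, An inequality related to the isoperimetric inequality, Bull. Amer. Math. Soc. 55 (1949).

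[17] Y. H. Qian, D. d'Humières, P. Lallemand, Lattice BGK models for Navier–Stokes equation, Europhys. Lett. 17 (1992).

[18] J. Quastel, H.-T. Yau, Lattice gases, large deviations, and the incompressible Navier–Stokes equations, Ann. of Math. 148 (1998).

[19] L. Saint-Raymond, From the BGK model to the Navier–Stokes equations, Ann. Sci. École Norm. Sup. 36 (2003).

[20] D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).

[21] R. Temam, Navier–Stokes Equations: Theory and Numerical Analysis, North-Holland, 1977.

[22] W.-A. Yong, L.-S. Luo, Nonexistence of H theorems for the athermal lattice Boltzmann models with polynomial equilibria, Phys. Rev. E 67 (2003).

[23] G. Zanetti, Hydrodynamics of lattice-gas automata, Phys. Rev. A 40 (1989).
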